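\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cnj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\newcommand{\ep}{\varepsilon}
\newcommand{\dt}{\delta}
\newcommand{\ld}{\lambda}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\I}{\operatorname{I}}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\Cr}{C^*_{\mathrm{r}}}

\title[Crossed products by exact groups]{Stable rank one or pure infiniteness for crossed products by minimal actions of exact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

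\begin{document}

\begin{abstract}
Let $G$ be a countable exact group which acts minimally and topologically freely on a compact Hausdorff space~$X$. We prove that the reduced crossed product $\Cr(G,X)$ has stable rank one if $X$ carries an invariant probability measure, and is purely infinite if it does not. There is no hypothesis on the dimension of~$X$, and neither the group nor the action is assumed to be amenable.
\end{abstract}

\maketitle

\section{Introduction}

Centrally large subalgebras were introduced by Archey and Phillips in~\cite{AP} as a tool for computing the stable rank of crossed products which need not be $Z$-stable. They showed that $C^*(\Z,X,h)$ has stable rank one when $h$ is minimal and $X$ maps onto the Cantor set. With Niu, they conjectured that the condition on $X$ is unnecessary. In this paper we show that the phenomenon behind this conjecture depends neither on the group~$\Z$ nor on amenability.

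Our result (Theorem~\ref{T:Main}) is the following. Let $G$ be a countable exact group acting minimally and topologically freely on a compact Hausdorff space~$X$. Then $\Cr(G,X)$ has stable rank one if there is an invariant probability measure, and is purely infinite otherwise. Whether finite simple crossed products of spaces always have stable rank one is recorded as open in~\cite{KP}. Our theorem settles this for topologically free actions of exact groups.

The closest earlier results are these.
\begin{itemize}
\item
The conjecture in~\cite{AP} was proved by Alboiu and Lutley~\cite{AL}. Li and Niu~\cite{LN} treated free minimal actions of~$\Z^d$, and their method reaches further amenable groups~\cite{Na}. Suzuki~\cite{Su} treated almost finite actions. By work of Glasner and Liu~\cite{GL}, all free minimal actions of amenable groups on finite dimensional spaces are covered.
\item
For nonamenable groups, Bell, Geffen, and Kerr~\cite{BGK} obtained stable rank one for generic actions in certain spaces of Cantor actions of free groups.
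\item
Pure infiniteness was proved for amenable actions of groups with paradoxical towers in~\cite{GGKN}, and for amenable actions of arbitrary nonamenable groups on zero dimensional spaces in~\cite{ET,LMW}.
\end{itemize}
Our theorem contains the nuclear cases, but its main content concerns nonnuclear crossed products of spaces of arbitrary dimension. There Rokhlin towers are unavailable, and dynamical comparison can fail~\cite{BP}. The analogous statement for \'etale groupoids is false, even for amenable ones~\cite{KM}.

Here is the plan of the proof. Following Dykema, Haagerup, and R{\o}rdam~\cite{DHR}, we reduce to finding, for a contraction $x$, a unitary $w$ such that $w(x\oplus0)$ has spectral radius less than one. The second summand is an arbitrarily small hereditary subalgebra. The unitary will depend only on the approximate propagation of~$x$, not on its coefficients. It can therefore be built on a factor of $X$ which is nearly zero dimensional, although possibly far from free.

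On the part of this factor where the orbit relation is close to hyperfinite, we construct an almost invariant function with small level sets, and $w$ moves mass up the levels. On the rest we construct a forest, along which $w$ plays ping-pong. The errors are closed sets of small measure. A comparison theorem (Theorem~\ref{T:Comp}) shows that they fit into the second summand.

Several ingredients are adapted from elsewhere. Halving a subequivalence by orienting a graph is in the spirit of the three-to-two cancellation of~\cite{GL}, as used in~\cite{ET}. The reduction to very small sets follows the theory of weak comparability~\cite{ArP}. Ordering a free group to make equivariant choices in a graph is an idea of Mineyev~\cite{Mi}. Lemma~\ref{L:Cut} is a general position argument of the kind used in~\cite{Li,Me}. We also draw on the simulation of independent labels in~\cite{AW}, random walk rounding~\cite{LM}, exhaustion by F{\o}lner sets~\cite{CFW}, and the random forests of~\cite{GaL}. Condition~(3) of Proposition~\ref{P:Forest} is a localized relative of Ozawa's ping-pong condition in~\cite{Oz2}.

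Section~\ref{S:Pre} contains notation and three preliminary constructions. Sections \ref{S:Tree} and~\ref{S:Comp} prove the comparison theorem. Section~\ref{S:Rand} gives continuous substitutes for random variables, which Section~\ref{S:Two} uses to produce the function and the forest. The main theorem is in Section~\ref{S:Main}, and examples are in Section~\ref{S:App}.

Our conventions are as follows. The group $G$ is countable and exact. Until Theorem~\ref{T:Main}, $X$ is an infinite compact Hausdorff space with a minimal action of~$G$, and $A=\Cr(G,X)$. We fix $x_*\in X$ and represent $A$ faithfully on $\ell^2(G)$ by
\[
f\dt_v=f(vx_*)\dt_v,\qquad u_g\dt_v=\dt_{gv}.
\]
Crossed products of factors of $X$ are regarded as subalgebras of~$A$.

\section{Marker factors and preliminary lemmas}\label{S:Pre}

We begin with the form in which exactness is used. The coupling in the proof is a standard one; compare~\cite{KT}.

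\begin{lem}\label{L:Part}
Let $K\subset G$ be finite and let $\ep>0$. There are a finite symmetric set $R\subset G$ and a random partition of $G$ with the following properties. If $v,w$ lie in the same part, then $vw^{-1}\in R$. For each $v$, the probability that $Kv$ is not contained in the part of $v$ is less than~$\ep$.
\end{lem}

\begin{proof}
By~\cite{Oz1}, $G$ has Property~A. That is, there are a finite set $R_0$ and probability vectors $\nu_v$ supported in $R_0v$ such that $\|\nu_v-\nu_{kv}\|_1<\ep/|K|$ for $k\in K$. Let $(t_z)_{z\in G}$ be independent standard exponential variables, and let $z(v)$ minimize $t_z/\nu_v(z)$. Then $z(v)=z(w)$ with probability at least
\[
\frac{\sum_z\min(\nu_v(z),\nu_w(z))}{\sum_z\max(\nu_v(z),\nu_w(z))}\geq1-\|\nu_v-\nu_w\|_1 .
\]
Take the fibers of $v\mapsto z(v)$ and $R=R_0^{-1}R_0$.
\end{proof}

Let $Y$ be a metrizable factor of $X$, with metric~$d$, and let $M(Y)$ be its set of invariant Borel probability measures. Put
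\[
\I(f)=\sup_{\mu\in M(Y)}\int f\,d\mu,\qquad \cp(E)=\I(1_E).
\]
We use three standard consequences of compactness and the Hahn--Banach Theorem.
\begin{enumerate}
\item[(F1)]
If uniformly bounded upper semicontinuous functions $f_n$ decrease to~$f$, then $\I(f_n)\to\I(f)$. In particular, a closed set with $\cp(E)<c$ has a closed neighborhood with the same property.
\item[(F2)]
Suppose a family of bounded upper semicontinuous functions contains, for each $\mu\in M(Y)$, a member with $\int f\,d\mu<\ep$. Then it has members $f_1,\dots,f_n$, not necessarily distinct, with $\I(\frac1n\sum f_i)<\ep$.
\item[(F3)]
If $f$ is continuous and $\int f\,d\mu>0$ for all $\mu\in M(Y)$, then $f+\sum_{i=1}^r(h_i\circ g_i-h_i)>0$ for some $h_i\in C(Y)_+$ and $g_i\in G$.
\end{enumerate}

\begin{dfn}
A \emph{set over $Y$} is a subset of $Y\times I$ for a finite set~$I$. We write $B\oplus D$ for the disjoint union and $nB$ for the disjoint union of $n$ copies.

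A \emph{move} is a triple $(i,g,j)$ with $g\in G$, acting by $(y,i)\mapsto(gy,j)$. A \emph{transport} on $D$ is a finite partition of $D$ into relatively open sets, with a move assigned to each. For compact $B$, we write $B\leq D$ if some transport on a compact subset of $D$ has image~$B$.

If $y_*$ is the image of~$x_*$, put $\wt D=\{(v,i)\in G\times I:(vy_*,i)\in D\}$. Transports lift to these sets, with the same fiber cardinalities.
\end{dfn}

The relation $\leq$ is transitive and additive, and $B\cup B'\leq B\oplus B'$. A transport on a compact set extends to a neighborhood. So if $U$ is open and $nB\leq U$, then $nB'\leq U$ for some compact neighborhood $B'$ of~$B$.

\begin{dfn}
For an open set $U$ over $Y$, let $[U]$ be the Cuntz class, over $\Cr(G,Y)$, of a positive diagonal matrix over $C(Y)$ with open support~$U$. For compact~$B$, write $B\precsim D$ if for every open $U\supset D$ there is an open $O\supset B$ with $[O]\leq[U]$.
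\end{dfn}

This relation is also transitive and additive. We verify it using the following criterion. If a matrix $T$ over $\Cr(G,Y)$ is bounded below on $\ell^2(\wt O)$, and has range in $\ell^2(\wt D)$ for some compact $D\subset U$, then $[O]\leq[U]$. With a partition of unity, this shows that $B\leq D$ implies $B\precsim D$.

\begin{dfn}
Let $\varphi\in C(X,[0,1])$ have infinite range. Let $Y\subset[0,1]^G$ be the image of $x\mapsto(\varphi(gx))_{g\in G}$, regard $\varphi$ as a function on~$Y$, and put $S=\{\varphi>0\}\subset Y$. We call $(Y,S)$ a \emph{marker factor}. It is \emph{$\dt$-thin} if $\cp(S)\leq\dt$.
\end{dfn}

Since $X$ has no isolated points, $\varphi$ can be supported in any nonempty open set. Choosing one with many disjoint translates gives a $\dt$-thin marker factor. The same construction can be made inside any infinite factor of~$X$. For the rest of this section and in the next two, $(Y,S)$ is a fixed marker factor.

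\begin{lem}\label{L:Cut}
For $k=1,\dots,n$, let $C_k\subset O_k$ be sets over~$Y$, with $C_k$ compact and $O_k$ open.
\begin{enumerate}
\item
There are compact sets $P_k\subset O_k$ with $C_k\subset\Int P_k$ and $\bigoplus_k\partial P_k\leq S$.
\item
If $Y$ is $\dt$-thin and the sets $O_k$ form a cover of~$Y$, there are $\gamma_k\in C_c(O_k,[0,1])$ with disjoint supports such that $\cp\{\sum\gamma_k<1\}<2\dt$.
\end{enumerate}
\end{lem}

\begin{proof}
Take each $P_k$ to be a finite union of boxes, each defined by finitely many conditions $\alpha\leq\varphi(gy)\leq\beta$ with $\alpha,\beta\in\mathbb{R}$. Perturb the endpoints so that all of them, for all~$k$, are distinct and nonzero. Then $\partial P_k$ is covered by sets $g^{-1}\{\varphi=t\}$, one for each of its endpoints~$t$. The level sets $\{\varphi=t\}$ are disjoint compact subsets of~$S$. This proves~(1).

For (2), choose the $C_k$ to cover~$Y$. The disjoint open sets $\Int P_k\setminus\bigcup_{l<k}P_l$ cover the complement of $\bigcup\partial P_k$. Now use~(F1).
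\end{proof}

\begin{lem}\label{L:Split}
Let $\pi$ be a transport on an open set~$D$. Suppose every point of the compact set $V$ has at least $2N$ preimages. Then $D$ contains $N$ disjoint open sets, each of whose images contains~$V$.
\end{lem}

\begin{proof}
Let $D_1,\dots,D_n$ be the pieces of~$\pi$. Choose continuous functions $w_l$ with values in $[0,1]$, vanishing off $\pi(D_l)$, with $\sum w_l\geq2N$ on~$V$. Put $s_l=w_1+\dots+w_l$. The $k$-th set is
\[
\bigcup_l\{t\in D_l:2k-2<s_l(\pi(t))<2k\}.
\]
To find a preimage of $v\in V$ in it, use the first $l$ with $s_l(v)>2k-2$.
\end{proof}

\begin{lem}\label{L:Sect}
For $j=1,\dots,k$ and $i=1,\dots,r_j$, let $\pi_{j,i}$ be a transport on an open set whose image contains the compact set~$B_j$. Then there are compact sets $V_j,T_j$ and open sets $O_j\supset V_j$ such that
\[
B_j=V_j\cup T_j,\qquad\bigoplus_jT_j\leq S,
\]
and such that each $\pi_{j,i}$ has a right inverse $\sigma_{j,i}$ on $O_j$ which is a transport made of the inverse moves.
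\end{lem}

\begin{proof}
Near any point of $B_j$, each $\pi_{j,i}$ has a right inverse given by a single move. By Lemma~\ref{L:Cut}, cover $B_j$ by the interiors of compact sets $P_{j,l}$ lying in such neighborhoods, with $\bigoplus_{j,l}\partial P_{j,l}\leq S$. On the open set $O_j=\bigcup_lP_{j,l}\setminus\bigcup_l\partial P_{j,l}$, the first $l$ with $v\in P_{j,l}$ is locally constant in~$v$. Use the right inverses belonging to this~$l$. Let $T_j$ be the intersection of $B_j$ with a small compact neighborhood of $\bigcup_l\partial P_{j,l}$, and put $V_j=\ov{B_j\setminus T_j}$.
\end{proof}

\section{Graphs and treelike systems}\label{S:Tree}

In this section we show how to replace a target $2U$ by~$U$, at the cost of a bounded number of copies of~$S$.

Let $V$ be compact, let $U$ be open, and let $\sigma\colon rV\to2U$ be an injective transport. We call the points $e\in rV$ \emph{half-edges}, and write $s(e)\in V$ for the vertex of~$e$. Two distinct half-edges $e,\ov e$ are \emph{partners} if $\sigma$ sends them to the two copies of one point of~$U$. In that case put $t(e)=s(\ov e)$. The half-edges having partners form a closed set, on which $t$ is a transport. If a closed set $F\subset rV$ contains no pair of partners, then $s(F)\leq U$, and some closed neighborhood of $F$ contains no pair of partners either.

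A \emph{walk} is a sequence $e_1,\dots,e_n$ of half-edges having partners, with $s(e_{k+1})=t(e_k)$ and $e_{k+1}\neq\ov{e_k}$. It is a \emph{cycle} if $n\geq1$ and the composite of its moves has the form $(i,1,i)$.

\begin{lem}\label{L:Graph}
There is a closed set $V_\infty\subset V$ such that:
\begin{enumerate}
\item
Every half-edge at $V_\infty$ has a partner at~$V_\infty$.
\item
There is no cycle in~$V_\infty$.
\item
For every open $O\supset V_\infty$ there is a closed set $F\subset rV$, containing no pair of partners, such that $(V\setminus O)\cup t(F)\subset\Int s(F)$. (Interiors are taken in~$V$.)
\end{enumerate}
\end{lem}

\begin{proof}
Call a closed set $F$ \emph{good} if it contains no pair of partners and $t(F)\subset\Int s(F)$. The empty set is good. Suppose $F$ is good, $F_1$ is closed and contains no pair of partners, and $t(F_1)\subset\Int(s(F)\cup s(F_1))$. Then
\begin{equation}\label{E:Union}
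F\cup\big(F_1\setminus s^{-1}(\Int s(F))\big)
\end{equation}
is good, and its set of vertices is $s(F)\cup s(F_1)$.

Let $V\setminus V_\infty$ be the union of the sets $\Int s(F)$ for good~$F$. Compactness and~(\ref{E:Union}) give~(3). Suppose $e$ has no partner, or $t(e)\in\Int s(F)$ for some good~$F$. Applying~(\ref{E:Union}) to a small closed neighborhood $F_1$ of $e$ gives $s(e)\notin V_\infty$. This proves~(1).

For (2) we label the half-edges. Suppose $e$ has a partner and $\sigma(e)$ is in the first copy of~$U$. Give $e$ a letter recording, for both $e$ and~$\ov e$, the copy of $V$ containing it and the move used by~$\sigma$. Give $\ov e$ the inverse letter. Letters are locally constant, the half-edges at a vertex have distinct letters, and walks spell reduced words. Fix a left invariant total order on the free group on these letters.

Suppose there is a cycle in~$V_\infty$. Reversing it if necessary, assume its word $w=a_1\cdots a_n$ satisfies $w>1$. Every walk spelling $w$ is a cycle. For $0\leq k<n$, let $Z_k$ be the set of vertices reached after $k$ steps of a walk in $V_\infty$ spelling~$w$. By~(1), these sets are clopen in~$V_\infty$. For $v\in Z=\bigcup Z_k$, put
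\[
p(v)=\max\{a_{k+1}\cdots a_n:v\in Z_k\}.
\]
Let $F_0$ consist of the half-edges, one at each $v\in Z$, carrying the first letter of~$p(v)$. Then $F_0$ is clopen in $rV_\infty$ and $t(F_0)\subset Z$.

Let $e\in F_0$ have letter~$a$, and write $p(s(e))=aq$. Then $q\leq p(t(e))$; when $q$ is empty, use $t(e)\in Z_0$ and $w>1$. Hence $p(s(e))\leq a\,p(t(e))$. If also $\ov e\in F_0$, the opposite inequality holds, so $q=p(t(e))$ begins with~$a^{-1}$. This is impossible because $aq$ is reduced. So $F_0$ contains no pair of partners.

Choose a closed neighborhood $F_1$ of $F_0$ with no pair of partners and with $F_1\cap rV_\infty=F_0$. The compact set $t(F_1)\setminus\Int s(F_1)$ misses~$V_\infty$, so it lies in $\Int s(F)$ for some good~$F$. Now~(\ref{E:Union}) shows that $Z$ misses~$V_\infty$, a contradiction.
\end{proof}

\begin{lem}\label{L:Div}
Let $B\subset Y\times I$ be compact, let $U$ be open, and suppose $2B\leq2U$. For every $L$ there is a compact set $\Sigma$ with $L\Sigma\leq Y\times I$ and $B\leq U\oplus S\oplus\Sigma$.
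\end{lem}

\begin{proof}
By Lemma~\ref{L:Sect}, write $B=V\cup T$ with $T\leq S$ and with an injective transport $2V\to2U$. For $v\in V_\infty$, let $p(v)$ be the largest word spelled by a walk from $v$ of length at most~$2L$. Call $v$ a \emph{sink} if $p(v)$ is empty. Otherwise select the half-edge at $v$ with the first letter of~$p(v)$. Exactly as in the previous proof, the selected half-edges form a clopen subset $F_0$ of $2V_\infty$ with no pair of partners.

No nonempty walk of length at most $2L$ joins two sinks, since either its word or the inverse exceeds~$1$. For $i=1,\dots,L$, walk $i$ steps from each sink, starting with its first half-edge. These $L$ transports are injective and have disjoint images. So some compact neighborhood $\Sigma$ of the sinks satisfies $L\Sigma\leq Y\times I$.

Let $F_1$ be a closed neighborhood of $F_0$ with no pair of partners. Then $s(F_1)\cup\Sigma$ contains a neighborhood of~$V_\infty$ in~$V$. Take $F$ for this neighborhood as in Lemma~\ref{L:Graph}(3). The set~(\ref{E:Union}) has no pair of partners, and its vertices together with $\Sigma$ cover~$V$.
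\end{proof}

\begin{dfn}
A \emph{system} over an open set $U$ consists of open sets $D_j\subset U$, transports $\pi_j$ on~$D_j$, and compact sets~$V_j$, for $j=1,\dots,k$. We call $j$ the \emph{type} and $V=\bigoplus V_j$ the \emph{source}. The system has \emph{format} $\mathbf{d}=(d_1,d_2,\dots)$ if every point of $V_j$ has at least $d_j$ preimages under~$\pi_j$. It is \emph{$\ep$-treelike} if there are functions $m_j\colon\wt D_j\to[0,1]$ such that:
\begin{enumerate}
\item[(T1)]
The sum of $m_j$ over each fiber of the lift of $\pi_j$ is at most~$1$.
\item[(T2)]
$m_j+m_l\geq1-\ep$ on $\wt D_j\cap\wt D_l$ whenever $j\neq l$.
\end{enumerate}
\end{dfn}

The number of types is not bounded in advance. By Lemma~\ref{L:Split}, an $\ep$-treelike system of format $4\mathbf{d}$ with source $V$ yields one of format $\mathbf{d}$ with source~$2V$.

\begin{lem}\label{L:TreeOp}
If $d_j\geq2^{j+4}$ for all~$j$, then the source of any $\frac13$-treelike system of format $\mathbf{d}$ over $U$ satisfies $V\precsim U$.
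\end{lem}

\begin{proof}
Choose $w_j\in C_c(D_j)_+$ with $w_j^2\leq1/d_j$, such that $w_j^2$ has sum $1$ on every fiber over a neighborhood $O_j$ of~$V_j$. For $v$ of type~$j$, put
\[
T\dt_v=\sum_{\pi_j(t)=v}w_j(t)\dt_t .
\]
This is a matrix over the crossed product. On $\bigoplus\ell^2(\wt O_j)$, write $T=T'+T''$, where $T'$ has the entries with $m_j(t)<\frac13$. By~(T1), each column of $T''$ has at most three entries. Columns of one type are orthogonal, so $\|T''\|^2\leq\sum3/d_j\leq\frac3{16}$. By~(T2), all columns of $T'$ are orthogonal, and their squared norms are at least~$\frac{29}{32}$. So $T$ is bounded below.
\end{proof}

\begin{lem}\label{L:Merge}
Let $d\geq1$ be an integer, let $\ep>0$, and suppose $2d^2B\leq2U$, with $B$ compact and $U$ open. Then there is an $\ep$-treelike system over $U\oplus2S$, with three types and format $(d,d,d)$, whose source $V'$ satisfies $B\leq V'$.
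\end{lem}

\begin{proof}
By Lemma~\ref{L:Sect}, write $dB=V\cup T$, with $T\leq S$ and with an injective transport $\sigma\colon2dO\to2U$ for some open $O\supset V$. Define partners and walks over $O$ as before, and take $V_\infty\subset V$ from Lemma~\ref{L:Graph}.

Apply Lemma~\ref{L:Part} to the group elements occurring in the transport~$t$. Each part contains a bounded number of vertices of~$\wt O$. By compactness and Lemma~\ref{L:Graph}(2), a small enough open set $O'$ with $V_\infty\subset O'\subset O$ has no cycle of length up to this bound. So within each part, the graph on $\wt{O'}$ is a finite forest. Choose a root in each tree, and let $m(e)$ be the probability that $e$ leads from its vertex to the parent. Then $m$ sums to at most $1$ at each vertex, and $m(e)+m(\ov e)\geq1-\ep$.

Take $F$ for $O'$ as in Lemma~\ref{L:Graph}(3). By Lemma~\ref{L:Cut}, there is a compact neighborhood $P$ of $(V\setminus O')\cup t(F)$ with $P\cap V\subset s(F)$ and $\partial P\leq S$. Let $T'\leq S$ be a compact neighborhood of~$\partial P$. Put
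\[
V''=V\setminus(\Int P\cup\Int T'),
\]
which is a compact subset of $O'\setminus P$. The half-edges at $V''$ and those in $F\cap s^{-1}(P)$ are distinct and are not partners. So their images in $U$ have disjoint open neighborhoods $U_1$ and~$U_2$.

For $j=1,2$, type $j$ uses the half-edges at $O'$ which are sent into the $j$-th copy of~$U_1$, with the function~$m$. Its source is the set of points of $V''$ with at least $d$ half-edges sent to the $j$-th copy of~$U$.

Let $B^*$ be the set of points of $B$ all of whose $d$ copies lie in $T\cup T'\cup P$. Then $dB^*\leq U_2\oplus2S$. This gives type~$3$, with $m_3=0$. Every other point of $B$ has a copy in~$V''$.
\end{proof}

The next lemma goes in the opposite direction. It is essential that all types share a single copy of~$S$.

\begin{lem}\label{L:Conv}
For every $M$ and every format $\mathbf{d}'$ there is a format $\mathbf{d}$ with the following property. If $V$ is the source of an $\ep$-treelike system of format $\mathbf{d}$ over~$U$, then $V\precsim C\oplus V'$, where:
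\begin{enumerate}
\item
$C$ is compact and $MC\leq U\oplus S$.
\item
$V'$ is the source of a $2\ep$-treelike system of format $\mathbf{d}'$ over an open set $U'$ with $\ov{U'}\leq S$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume $\mathbf{d}'$ is increasing and $d_n'\geq\max(M,2^{n+4})$. Define $r_j$ recursively by
\[
r_j=4d'_{q_j+1}\Big(1+2\sum_{l<j}r_l\Big),
\]
where $q_j$ is the number of triples $(j',l,i)$ with $l<j'\leq j$ and $i\leq r_l$. Number all such triples in order of increasing first coordinate. Put $d_j=2Mr_j$.

Given the system, split $D_j$ into $Mr_j$ pieces by Lemma~\ref{L:Split}, and apply Lemma~\ref{L:Sect} with $B_j=MV_j$. We get $MV_j=V_j^0\cup T_j$, open sets $O_j\supset V_j^0$, and injective transports $\sigma_{j,i}\colon O_j\to D_j$ for $i\leq r_j$, with disjoint images for each fixed~$j$. Let $V^*$ be the set of points of $V$ all of whose copies lie in~$\bigoplus T_j$. Then $MV^*\leq S$ and $V\leq V^*\oplus\bigoplus V_j^0$. Replace $D_j$ by $\bigcup_i\sigma_{j,i}(O_j)$, and $\pi_j$ by the map inverting the~$\sigma_{j,i}$. Conditions (T1) and (T2) persist.

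By Lemma~\ref{L:Cut}, choose compact $P_j$ with $V_j^0\subset P_j\subset O_j$ and open $U_j'$ with $\partial P_j\subset U_j'\subset O_j$, such that $U'=\bigoplus U_j'$ satisfies $\ov{U'}\leq S$. Put $P=\bigoplus P_j$.

For a triple $\tau=(j,l,i)$, put
\[
D_\tau=\sigma_{l,i}^{-1}(D_j)\subset O_l,\qquad\pi_\tau=\pi_j\circ\sigma_{l,i},\qquad m_\tau=m_j\circ\sigma_{l,i}.
\]
These data, over $\bigoplus O_l$, satisfy~(T1). They satisfy (T2) with~$2\ep$. Indeed, let $(j_1,l,i_1)\neq(j_2,l,i_2)$, and let $t_1,t_2$ be the images of one point under $\sigma_{l,i_1},\sigma_{l,i_2}$. If $i_1=i_2$, use the original~(T2). Otherwise
\[
m_{j_1}(t_1)+m_{j_2}(t_2)\geq2-2\ep-m_l(t_1)-m_l(t_2)\geq1-2\ep .
\]

For $v\in P_j$, each of the $r_j$ points $\sigma_{j,i'}(v)$ satisfies at least one of the following open conditions.
\begin{enumerate}
\item[(a)] It is in none of the sets $\sigma_{l,i}(P_l)$ with $l<j$.
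\item[(b)] It is in $\sigma_{l,i}(\Int P_l)$ for some $l<j$ and some~$i$.
\item[(c)] It is in $\sigma_{l,i}(U_l')$ for some $l<j$ and some~$i$.
\end{enumerate}
By the pigeonhole principle, $P_j$ is a union of compact sets $P_j^a$, $P_\tau^b$, and $P_\tau^c$, for $\tau=(j,l,i)$, on each of which the corresponding condition holds at least $4d'_{q_j+1}$ times.

The points satisfying (a) for $P_j^a$ can be taken from a compact set, and these compact sets are disjoint for different~$j$. So $2M\bigoplus P_j^a\leq U$ by Lemma~\ref{L:Split}. Put $C=V^*\oplus2\bigoplus P_j^a$. Restricting the $D_\tau$ to $U'$ and splitting gives a system as in~(2), with source $V'=2\bigoplus P_\tau^c$. Let $P'\subset P$ be the union of all $P_j^a$ and~$P_\tau^c$. It remains to prove that $P\precsim2P'$.

Restrict the $D_\tau$ to $\Int P$ instead, and take the operator of Lemma~\ref{L:TreeOp} for the source $2\bigoplus P_\tau^b$. Precompose it with cutoff functions equal to $1$ near the sets $P_\tau^b\subset P$, and rescale. We get a row $T=(T_1,T_2)$ of matrices with ranges in $\ell^2(\wt P)$, such that $\|T\zeta\|\geq2\|\zeta\|$ for pairs $\zeta$ supported over a neighborhood $O^b$ of~$\bigcup P_\tau^b$. Both $T_1$ and $T_2$ strictly lower the index~$j$, so $T_2$ is nilpotent.

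Let $\chi$ be a cutoff function, compactly supported in a given neighborhood of~$P'$, and equal to $1$ on a smaller neighborhood~$O'$. For $\xi$ supported over $O'\cup O^b$, put
\[
\eta=(1-T_2)^{-1}T_1\xi,\qquad\zeta=(\xi,\eta).
\]
Then $T\zeta=\eta$. Write $\zeta=\zeta'+\zeta''$, with $\zeta'$ supported over $O^b$ and $\zeta''$ over $O'\setminus O^b$. We have
\[
\|\zeta'\|+\|\zeta''\|\geq\|\eta\|\geq2\|\zeta'\|-\|T\|\,\|\zeta''\|.
\]
Hence $\|\xi\|\leq(2+\|T\|)\|\zeta''\|\leq(2+\|T\|)\|\chi\zeta\|$. So $\xi\mapsto\chi\zeta$ is bounded below over a neighborhood of~$P$.
\end{proof}

\section{Cuntz comparison for sets of small measure}\label{S:Comp}

We first treat sets which are small in a combinatorial sense, and then pass to measures.

\begin{prp}\label{P:Weak}
For every $n$ there is $L$ such that $L\Sigma\leq nS$ implies $\Sigma\precsim8S$.
\end{prp}

\begin{proof}
We prove the following by induction on~$n$. There are $\mathbf{d}$ and $\ep>0$ such that $V\precsim8S$ whenever $V$ is the source of an $\ep$-treelike system of format $\mathbf{d}$ over an open set whose compact subsets are all $\leq nS$. The proposition is the case of one type, with $m_1=0$. For $n\leq8$, use Lemma~\ref{L:TreeOp}.

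Let $n\geq9$ and put $n_1=\lceil(n+1)/2\rceil$, so that $n_1+3<n$. Take $\mathbf{d}''$ and $\ep''$ for $n_1+3$. Put $d=\max(d_1'',d_2'',d_3'')$. Let $\mathbf{d}$ be given by Lemma~\ref{L:Conv} for $M=2d^2$ and $\mathbf{d}'=(d_4'',d_5'',\dots)$, and put $\ep=\ep''/2$.

Then $V\precsim C\oplus V'$ with $MC\leq2n_1S$. Apply Lemma~\ref{L:Merge} to~$C$, getting a system over $(n_1+2)S$. Its direct sum with the system for $V'$ is $\ep''$-treelike and has format~$\mathbf{d}''$. The induction hypothesis applies to this sum.
\end{proof}

For $f\in C(Y)_+$, write $\langle f\rangle=\bigoplus_{n\geq1}\{f\geq n\}$.

\begin{lem}\label{L:Line}
If $f_i,f_i'\in C(Y)_+$ and $\sum_{i=0}^rf_i'\geq\sum_{i=0}^rf_i+r+3$, then $\bigoplus\langle f_i\rangle\leq\bigoplus\langle f_i'\rangle$.
\end{lem}

\begin{proof}
Choose $\kappa>0$ with $\kappa\sum f_i\leq1$. Over a point of~$Y$, give the element $(i,n)$ of the left and right sides, respectively, the position
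\[
(1+\kappa)\Big(n+\sum_{l<i}f_l\Big)\qquad\text{or}\qquad n-1+\sum_{l<i}(f_l'-1)_+ .
\]
Positions on the left are more than $1$ apart, and each is within $\frac12$ of a position on the right. Send each element of the right side to the element of the left side within distance~$\frac12$, if there is one. Positions are continuous, so this is a transport on a compact set.
\end{proof}

\begin{thm}\label{T:Comp}
Let $(Y,S)$ be a marker factor. If $E\subset Y$ is closed and $\mu(E)<\mu(S)$ for all $\mu\in M(Y)$, then $E\precsim11S$.
\end{thm}

\begin{proof}
Write $B\leq_0U$ if there is $n$ such that for every $L$ there is a compact $\Sigma$ with $L\Sigma\leq nY$ and $B\leq U\oplus\Sigma$. Enlarging $\Sigma$ to an open set and applying Lemma~\ref{L:Div} shows that, for open~$U$,
\begin{equation}\label{E:Halve}
2B\leq_02U\quad\text{implies}\quad B\leq_0U\oplus S .
\end{equation}

By (F1), there are a continuous $f\geq1_E$ and $f'\in C_c(S,[0,1])$ with $\int f\,d\mu<\int f'\,d\mu$ for all~$\mu$. By~(F3), $f'+\sum h_i\circ g_i>f+\sum h_i$ for suitable $h_i$ and~$g_i$. Multiply by a large $k=2^N$ and apply Lemma~\ref{L:Line}. With $C=\bigoplus\langle kh_i\rangle$, we get
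\[
kE\oplus C\leq kS\oplus C .
\]

Let $\pi$ be a transport implementing this relation. Let $D_i$ be the set of points which reach $kE$ after exactly $i$ applications of~$\pi$. These sets are compact and disjoint. Given~$L$, put $\Sigma=\bigcap_{i=1}^L\pi^i(D_i\cap C)$, so that $L\Sigma\leq C$. Following preimages from a point of~$kE$, we either reach $kS$ within $L$ steps or find that the point is in~$\Sigma$. So $kE\leq kS\oplus\Sigma$. Thus $2^NE\leq_02^NS$.

By~(\ref{E:Halve}) and downward induction, $2^jE\leq_0(2^j+2)S$ for $0\leq j\leq N$. So $E\leq_03S$. By minimality, $Y\leq n'S$ for some~$n'$. Proposition~\ref{P:Weak} now gives $E\precsim3S\oplus8S$.
\end{proof}

\begin{cor}\label{C:Hole}
Let $h\in C(X)_+$ be nonzero. There are a marker factor~$Y_0$, a number $c>0$, and orthogonal $h_1,\dots,h_4\in C(X)_+\cap\ov{hAh}$ with the following property. If $E\subset Y_0$ is closed and $\mu(E)<c$ for all $\mu\in M(Y_0)$, then for each $i$ there is a contraction $r\in\ov{h_iA}$ such that $r^*r\in C(Y_0)$ and $r^*r=1$ on~$E$.
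\end{cor}

\begin{proof}
Choose $\varphi$ whose support has $44$ disjoint translates in $\{h>0\}$. Let each $h_i$ be the sum of eleven of the corresponding translates of~$\varphi$. If $n$ translates of $S$ cover~$Y_0$, take $c=1/n$. Theorem~\ref{T:Comp} gives $f\in C(Y_0,[0,1])$, equal to $1$ on~$E$, which is Cuntz subequivalent to~$h_i$. By Proposition~2.4 of~\cite{R2}, $(2f-1)_+=r^*r$ for some $r\in\ov{h_iA}$.
\end{proof}

\section{Replacing independent random variables}\label{S:Rand}

The constructions of the next section would be easy if we could label the points of $Y$ independently at random. We need continuous labels which work for all invariant measures at once. In this section and the next, $M(Y)$ is assumed nonempty.

\begin{lem}\label{L:Sign}
Let $Y$ be a $\dt$-thin marker factor, let $\Psi_1,\dots,\Psi_n\in C(Y)$, and let $\ep>0$. There is $\zeta\in C(Y,[-1,1])$ such that $\I(1-\zeta^2)<3\dt$ and $|\int\zeta\Psi_l\,d\mu|<\ep$ for all $l$ and all $\mu\in M(Y)$.
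\end{lem}

\begin{proof}
Cover $Y$ by open sets $O_1,\dots,O_q$ on which each $\Psi_l$ varies by less than~$\ep/2$. Let $\kappa>0$ be small. Let $\omega\colon\mathbb{R}\to[-1,1]$ be a $\kappa$-Lipschitz function of some period~$T$, with mean zero, such that $1-\omega^2$ has mean less than~$\dt/2$. Choose a nonempty open set $U$ with $\cp(U)<\kappa/(qT)$.

Apply Lemma~\ref{L:Cut}(2) to a finite cover by sets $O_{k(\alpha)}\cap g_\alpha^{-1}U$, getting functions~$\gamma_\alpha$. Put
\[
w_\alpha=\gamma_\alpha\circ g_\alpha^{-1},\qquad
s_\alpha=\sum_{\beta\leq\alpha,\ k(\beta)=k(\alpha)}w_\beta,\qquad
\zeta=\sum_\alpha\gamma_\alpha\cdot\omega(s_\alpha\circ g_\alpha).
\]
For fixed~$k$, the function $\sum_{k(\alpha)=k}w_\alpha\omega(s_\alpha)$ vanishes off~$U$. At each point it is a Riemann sum for~$\omega$, of mesh at most~$1$. By invariance of~$\mu$,
\[
\sum_{k=1}^q\Big|\int\sum_{k(\alpha)=k}\gamma_\alpha\,\omega(s_\alpha\circ g_\alpha)\,d\mu\Big|\leq qT\mu(U)+\kappa\leq2\kappa .
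\]
So $|\int\zeta\Psi_l\,d\mu|\leq\ep/2+2\kappa\|\Psi_l\|$. The same argument for $1-\omega^2$ gives $\I(1-\zeta^2)\leq2\dt+\dt/2+3\kappa$.
\end{proof}

We use this lemma as follows. The integral of a finite sum of terms $\Psi(y)\zeta(gy)$, with $\Psi$ continuous, has the form $\int\zeta\Psi'\,d\mu$. So finitely many such integrals can be made arbitrarily small, uniformly in~$\mu$. We say that they are \emph{balanced}.

Let $I$ and $W\subset G$ be finite. A \emph{cost with window~$W$} assigns to $\xi\in C(Y\times I,[0,1])$ a function $\mathcal{C}(\xi)$ on $Y$ which is a finite sum of terms
\[
\psi(y)\,P\big(y,\xi(g_1y,i_1),\dots,\xi(g_ny,i_n)\big),\qquad g_k\in W,
\]
subject to three conditions. First, $P$ is continuous, and affine in each of its last $n$ variables. Second, either $\psi$ is continuous, or $\psi$ is bounded and upper semicontinuous and $\psi,P\geq0$. Third, for some $\eta>0$, we have $\psi(y)=0$ unless $d(g_ky,g_ly)\geq\eta$ for all $k\neq l$ with $i_k=i_l$.

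\begin{lem}\label{L:Round}
Let $Y$ be a $\dt$-thin marker factor and let $p\in C(Y\times I,[0,1])$. Let $\mathcal{C}_l$ be finitely many costs with window $W$ such that $\I(\mathcal{C}_l(p))<\alpha_l$. Then there is $\xi\in C(Y\times I,[0,1])$ with $\I(\mathcal{C}_l(\xi))<\alpha_l$ for all~$l$, and
\[
\I\big(\xi(\cdot,i)(1-\xi(\cdot,i))\big)\leq3|W|\sqrt\dt\qquad\text{for all }i\in I .
\]
\end{lem}

\begin{proof}
By~(F1), halving~$\eta$, we may replace the coefficients $\psi$ by continuous majorants. It suffices to modify one coordinate $\xi=\xi(\cdot,i)$ at a time.

Join $y$ to $gy$ if $g\in WW^{-1}$ and $d(y,gy)\geq\eta$. This graph is closed and has degree less than $q=|W|^2$. So it has a Borel coloring with $q$ colors, and compact independent sets have independent neighborhoods. For each $\mu$ we therefore get $f_1,\dots,f_q\in C(Y,[0,1])$, with disjoint independent supports, such that $\int(1-\sum f_k^2)\,d\mu<\dt$. By~(F2), there is a list of $n$ such $q$-tuples for which the average of these integrals is less than $\dt$ for every~$\mu$. Repeating the list, we take $n$ as large as we like. Put $\ld=1/(n\dt)$.

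Start with $\xi=p(\cdot,i)$, and write $\Phi=\xi(1-\xi)$. For each of the $nq$ functions $f$ in turn, replace $\xi$ by $\xi+\sqrt\ld\,\Phi f\zeta$, with a new $\zeta$ from Lemma~\ref{L:Sign}. The values stay in $[0,1]$.

Since the support of $f$ is independent, the change in each cost is linear in~$\zeta$. The change in $\Phi$ is a linear term minus $\ld\Phi^2f^2\zeta^2$. Balance all linear terms so that their total over all steps is negligible. Then the bounds on the costs are preserved, and $\int\Phi\,d\mu$ is nonincreasing up to a negligible error.

Fix~$\mu$, and let $a$ be the final value of $\int\Phi\,d\mu$. During one $q$-tuple, $\Phi$ changes uniformly by at most $q\sqrt\ld$. So this tuple decreases $\int\Phi\,d\mu$ by at least
\[
\ld\Big(a^2-\int\Big(1-\sum f_k^2\Big)d\mu-3q\dt-o(1)\Big),
\]
with $o(1)\to0$ uniformly as $n\to\infty$. The total decrease is at most~$\frac14$. Hence $a^2\leq(3q+2)\dt$ for large~$n$.
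\end{proof}

\section{An almost invariant function and a forest}\label{S:Two}

This section contains the two constructions from which the unitary is assembled. The first produces a function with small level sets on one part of~$Y$, and a kernel with small return probabilities on the rest. The second turns the kernel into a forest.

Let $W\subset G$ be finite and symmetric, with $1\in W$. A \emph{kernel with range~$W$} is a Borel function $Q\colon Y\times G\to[0,1]$, vanishing off $Y\times W$, such that $Q(y,g)=Q(gy,g^{-1})$ and $\sum_gQ(y,g)\leq1$. It acts by
\[
(Qf)(y)=\sum_gQ(y,g)f(gy)
\]
as a selfadjoint contraction, both on $L^2(\mu)$ and on $\ell^2(Gy)$ for each orbit~$Gy$. We use the trace
\[
\tau_\mu(T)=\int\langle T\dt_y,\dt_y\rangle_{\ell^2(Gy)}\,d\mu(y)
\]
on the von Neumann algebra of the orbit relation. Note that it is the orbit, and not the group, which appears here.

\begin{prp}\label{P:Level}
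For every $c>0$ there are $N$ and $\theta>0$ with the following property. Let $K\subset G$ be finite and let $\ep,\rho>0$. Then there is $W$ such that for every $L$ and all sufficiently small~$\dt$, every $\dt$-thin marker factor $Y$ carries a continuous function $\Lambda\colon Y\to[1,N]$, closed sets $Z_1,\dots,Z_N,E_1$, and a continuous kernel $Q$ with range~$W$, such that:
\begin{enumerate}
\item
$\cp(Z_j)<c$, and $\Lambda=j$ on a neighborhood of~$Z_j$.
\item
$\cp(E_1)<c/2$.
\item
If $y\notin E_1$, then $|\Lambda(ky)-\Lambda(y)|<\ep$ for all $k\in K$.
\item
If $y\notin E_1\cup\bigcup_jZ_j$, then $(Q1)(y)>\theta$.
\item
$\tau_\mu(Q^{2L})\leq\rho^{2L}$ for all $\mu\in M(Y)$.
\end{enumerate}
\end{prp}

\begin{proof}
Let $H_s$ be convolution with the centered Gaussian of variance~$s$. Choose disjoint compact intervals $J_1,\dots,J_N$ and smooth functions $\psi_0,\dots,\psi_N\geq0$, bounded with bounded derivatives, as follows. For $j\geq1$ we require $\psi_j\geq1$ on $J_j$ and $(H_1\psi_j)(0)<c/2$. We also require $\psi_0\geq1$ off $\bigcup\Int J_j$ and $(H_1\psi_0)(0)<c/16$. Choose $\theta$ with $\theta\|\psi_j''\|<c/16$ for all~$j$. Fix a Lipschitz function $\kappa\colon\mathbb{R}\to[1,N]$ equal to $j$ near~$J_j$.

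We may assume $K$ is symmetric and contains~$1$. Let $\ep_1>0$ be small, depending only on $c$, $K$, and~$\ep$. Put $\alpha=\frac12(\ep_1/2|K|)^2$, and choose $t$ with $(1-\alpha)^t\leq\ep_1\rho$. Put $W=K^t$. Given~$L$, put $W'=K^{2tL}$.

\emph{Step 1: decompositions.}
By a \emph{decomposition} we mean a triple $(Q,\chi,\beta)$ of the following kind: $Q$ is a continuous kernel with range~$W$, $\chi\in C(Y,[0,1])$, and $\beta$ is a transport into~$Y$, defined near the support of~$\chi$, with moves in~$W'$. For $\eta>0$, its \emph{$\eta$-defect} is the upper semicontinuous function
\begin{align*}
&|1-\chi^2-Q1|(y)+\rho^{-2L}\langle Q^{2L}\dt_y,\dt_y\rangle\\
&\quad+\sum_{k\in K}\Big(|\chi(y)-\chi(ky)|+\min(\chi(y),\chi(ky))\,1_{\{d(\beta(y),\beta(ky))\geq\eta\}}\Big).
\end{align*}
We claim that for every $\eta$ and $\mu$ there is a decomposition whose $\eta$-defect has integral less than~$4\ep_1$.

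Start with $C=Y$. Call a nonempty set $T\subset W'z\cap C$ a \emph{piece with base~$z$} if there are at most $\ep_1|T|$ pairs $(y,k)\in T\times K$ with $ky\in C\setminus T$. If the bases of pieces have positive measure, remove from $C$ a Borel family of disjoint pieces of positive total measure. By countable transfinite exhaustion, we reach a set $C$ for which almost no point is the base of a piece. Let $\beta$ send each removed point to the base of its piece. The pairs $(y,k)$ such that $y$ and $ky$ are neither both in $C$ nor in one piece have total measure at most~$2\ep_1$.

Let $P$ be the lazy random walk on $C$ which uses each $k\in K$ with probability $1/(2|K|)$ when $ky\in C$, and otherwise stays put. Then $P\geq0$. By Cheeger's inequality, its compression to $W'z\cap C$ has norm at most $1-\alpha$ for almost every~$z$. So $Q=P^t$ satisfies
\[
Q1=1_C,\qquad\tau_\mu(Q^{2L})\leq(1-\alpha)^{2tL}\leq\ep_1\rho^{2L}.
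\]
Thus the Borel triple $(Q,1_{Y\setminus C},\beta)$ has defect integral at most~$3\ep_1$.

Approximate $Q$ in measure by continuous symmetric functions $Q'$, and divide by $\max(1,Q'1(y),Q'1(gy))$ to get kernels. Restrict $\beta$ to a large compact set on which its move is locally constant, and extend it to a neighborhood. Approximate $1_{Y\setminus C}$ by a function $\chi$ supported in this neighborhood. This proves the claim.

\emph{Step 2: a martingale.}
Let $J$ be large and then $\dt$ small, depending only on $c$, $\ep_1$, and~$|W'|$. We proceed in $J$ rounds, starting with $\eta_1=1$. In round~$n$, use (F2) to choose a list of decompositions whose average $\eta_n$-defect has integral less than $4\ep_1$ for every~$\mu$. Give its members equal weights with sum~$1/J$. Number the decompositions from all rounds consecutively as $(Q_i,\chi_i,\beta_i)$, with weights~$\ld_i$. For each $i$ in turn, choose $\zeta_i$ by Lemma~\ref{L:Sign}, and put
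\[
D_i=\chi_i\cdot(\zeta_i\circ\beta_i),\qquad F_i=\sum_{l\leq i}\sqrt{\ld_l}\,D_l,\qquad v_i=\sum_{l\leq i}\ld_lD_l^2\leq1 .
\]
We choose $\zeta_i$ to balance, with negligible total error, the integrals of
\[
D_i\cdot(H_{1-v_{i-1}}\psi_j)'(F_{i-1})\qquad\text{and}\qquad(D_i\circ k-D_i)(F_{i-1}\circ k-F_{i-1})
\]
for all $j$ and all $k\in K$. At the end of round~$n$, choose $\eta_{n+1}<\eta_n$ such that all $\zeta_i$ of this round vary by less than $\ep_1$ over distances less than~$\eta_{n+1}$.

Let $F$ and $v$ be the final values of $F_i$ and~$v_i$. Put $Q=\sum\ld_iQ_i$. Convexity of $T\mapsto\tau_\mu(T^{2L})$ on selfadjoint elements gives~(5). Also
\begin{equation}\label{E:Var}
\I(|1-v-Q1|)\leq4\ep_1+3|W'|\dt\leq5\ep_1 .
\end{equation}

Fix $k\in K$. Let $T_n$ be the set of $y$ such that $\eta_{n+1}\leq d(gy,g'ky)<\eta_n$ for some $g,g'\in W'$. For $i$ in round~$n$, the function $(D_i\circ k-D_i)^2$ is at most four times the $\eta_n$-defect plus $2\ep_1+4\cdot1_{T_n}$. Each point lies in at most $|W'|^2$ of the sets~$T_n$. Since the cross terms are balanced,
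\begin{equation}\label{E:Grad}
\I\big((F\circ k-F)^2\big)\leq19\ep_1+4|W'|^2/J\leq20\ep_1 .
\end{equation}

By Taylor's formula and the heat equation,
\[
(H_{1-v_i}\psi_j)(F_i)-(H_{1-v_{i-1}}\psi_j)(F_{i-1})=\sqrt{\ld_i}\,D_i\,(H_{1-v_{i-1}}\psi_j)'(F_{i-1})+O(\ld_i^{3/2}).
\]
Since $\ld_i\leq1/J$, summing gives $\I((H_{1-v}\psi_j)(F))\leq(H_1\psi_j)(0)+c/16$. On $Z=\{v\geq1-2\theta\}$ we have $\|H_{1-v}\psi_j-\psi_j\|<c/16$. Hence
\begin{equation}\label{E:Gauss}
\I\big(1_Z\,\psi_j(F)\big)\leq(H_1\psi_j)(0)+c/8 .
\end{equation}

\emph{Step 3: the conclusion.}
Put $\Lambda=\kappa\circ F$ and $Z_j=Z\cap F^{-1}(J_j)$. Let $E_1$ be the union of the three closed sets
\[
Z\setminus\bigcup_jF^{-1}(\Int J_j),\qquad\{1-v-Q1\geq\theta\},\qquad\bigcup_{k\in K}\{|\Lambda\circ k-\Lambda|\geq\ep\}.
\]
By~(\ref{E:Gauss}), condition (1) holds and the first set has capacity less than $3c/16$. By (\ref{E:Var}) and~(\ref{E:Grad}), the other two have capacity less than $c/8$ when $\ep_1$ is small enough. Conditions (2), (3), and (4) follow.
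\end{proof}

\begin{prp}\label{P:Forest}
For all $c\in(0,1]$ and $\theta>0$ there is $D_0$ with the following property. For every $N_1$ and every finite symmetric $R\subset G$ containing~$1$, there is $\rho>0$ such that for all $W$ and $\ep>0$ there is $L$ for which the following holds whenever $\dt$ is sufficiently small.

Let $Y$ be a $\dt$-thin marker factor, and let $\mathcal{U}$ be an open cover of $Y$ with at most $N_1$ members. Let $Q$ be a continuous kernel with range~$W$ such that $\tau_\mu(Q^{2L})\leq\rho^{2L}$ for all~$\mu$. Then there are closed sets $E_2,E_3\subset Y$ with $\cp(E_2)<c/2$ and $\cp(E_3)<c$, a unitary $u\in\Cr(G,Y)$, and $b\in\Cr(G,Y)$, such that:
\begin{enumerate}
\item
$u$ commutes with the characteristic functions of the parts of a partition of $G$ which refines $\{\wt O:O\in\mathcal{U}\}$.
\item
$\|b\|^2\leq D_0$, and $b$ has range in $\ell^2(\wt E_3)$.
\item
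Put $Y'=\{Q1\geq\theta\}\setminus\Int E_2$. For every probability measure $\nu$ on $G$ there are $\Omega\subset G$ with $\nu(\Omega)>1-\ep$, and sets $C_-,C_+,C_0\subset G$ with $RC_i\cap C_j=\varnothing$ for $i\neq j$, such that, with $\Omega'=\Omega\cap\wt{Y'}$:
\begin{enumerate}
\item
$\langle u\dt_v,\dt_w\rangle=0$ for $v\in\Omega'\setminus C_-$ and $w\in\Omega'\setminus C_+$.
\item
$b$ is isometric on $\ell^2(\Omega'\setminus C_0)$.
\end{enumerate}
\end{enumerate}
\end{prp}

\begin{proof}
\emph{Step 1: constants.}
Put $c'=c/20$. Choose $D_1$ with $e^{-D_1c\theta/8}<c'/2$, and an integer $D_0>4D_1^2/c'$. Given $N_1$ and~$R$, choose in turn $s>0$, $D\geq D_1$, an integer $m\geq D$, and $\rho>0$, such that
\[
\frac{N_1s}{\theta^2}<\frac{c'}4,\qquad e^{-Ds}<\frac{c'}4,\qquad\frac{32D^2}m<c',\qquad\frac{16\rho}{c\theta}<\frac{c'}2,
\]
and
\begin{equation}\label{E:Rho}
\sum_{n\geq1}n|R|\,(12D\rho|R|)^n<c'.
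\end{equation}
Given $W$ and~$\ep$, put $K_1=W^{4m}$. Apply Lemma~\ref{L:Part} to $K_1RK_1$ and~$\ep$, getting a finite set~$R'$. Put $L=3m|W^2|\,|K_1|\,|R'|+1$. All windows below depend only on these data, so the bounds in Lemma~\ref{L:Round} are as small as we need when $\dt$ is small.

\emph{Step 2: hubs and cells.}
Apply Lemma~\ref{L:Round} with one coordinate and $p=c/4$, for the cost $\xi(y)$ and the cost
\[
\sum_{g,g'}Q(y,g)Q(y,g')\Big[\omega\cdot\big(\xi(gy)-\tfrac c4\big)\big(\xi(g'y)-\tfrac c4\big)+1-\omega\Big].
\]
Here $\omega$ is a continuous $[0,1]$-valued function of $d(gy,g'y)$ which is $0$ near zero and $1$ outside a small neighborhood of zero. Since $\tau_\mu(Q^2)\leq\rho^2$, (F1) lets us choose $\omega$ so that the second cost has $\I<2\rho^2$ at~$p$. This cost dominates $(Q\xi-\frac c4Q1)^2$.

We get $\xi$ with $\I(\xi)<c/2$. Put $E_3=\{\xi\geq\frac12\}$ and $\gamma_0=(2\xi-1)_+$. Then $\cp(E_3)<c$. Since $|\gamma_0-\xi|\leq2\xi(1-\xi)$, we have $\I(|Q\gamma_0-\frac c4Q1|)\leq2\rho$. Therefore
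\begin{equation}\label{E:Hub}
\I\big(1_{\{Q1\geq\theta\}}\,e^{-D_1Q\gamma_0}\big)<c'.
\end{equation}

Take $\gamma_1,\dots,\gamma_{N_1}$ for $\mathcal{U}$ from Lemma~\ref{L:Cut}(2). For $k\geq1$, let $T_k$ be the set where $\gamma_k=1$, $Q1\geq\theta$, and $Q^2\gamma_k\leq s$. In $L^2(\mu)$ we have
\[
s\mu(T_k)\geq\|Q1_{T_k}\|^2\geq\Big(\int_{T_k}Q1\,d\mu\Big)^2\geq\theta^2\mu(T_k)^2 .
\]
So $\cp(T_k)\leq s/\theta^2$, and
\begin{equation}\label{E:Cell}
\I\Big(1_{\{Q1\geq\theta\}}\exp\Big(-D\sum_{k\geq1}\gamma_k\,Q^2\gamma_k\Big)\Big)<c'.
\end{equation}

\emph{Step 3: edges.}
Put $I=\{1,\dots,3m\}\times W^2$. Regard $(y,i,g)\in Y\times I$ as an edge from $y$ to~$gy$, with \emph{time}~$i$. Its \emph{kind} is \emph{early} if $i\leq m$, \emph{late} if $m<i\leq2m$, and \emph{hub} otherwise. For early and late edges put
\[
p(y,i,g)=\tfrac Dm\,Q^2(y,g),\qquad\alpha(y,i,g)=\sum_{k\geq1}\gamma_k(y)\gamma_k(gy).
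\]
For hub edges put $p(y,i,g)=\frac{D_1}mQ(y,g)$ and $\alpha(y,i,g)=\gamma_0(gy)$.

A \emph{route} of length $n$ traverses $n$ edges, in either direction, with a step by an element of $R$ before, between, and after them. Weight it by the product of the values of $p$ on its edges. Let $T=4DQ^2+2D_1Q$, and let $T_R$ be the sum of the translations by elements of~$R$. For $1\leq n\leq L$, the weights of routes of length $n$ from $y$ to itself have total integral
\[
\tau_\mu\big(T_R(TT_R)^n\big)\leq|R|\,(6D\rho|R|)^n,
\]
by H\"older's inequality. By (\ref{E:Rho}) and~(F1), we can choose $\eta'>0$ as follows. Sum $n2^n$ times the weight over all routes from $y$ of length $1\leq n\leq L$ which end within distance at most $\eta'$ of~$y$. Then the resulting function of $y$ has $\I<c'$.

Choose $\eta>0$ such that $d(y,y')<\eta$ implies $d(gy,gy')\leq\eta'$ for all $g\in W^2$. Call $(y,i,g)$ and $(y',i,g)$ \emph{parallel} if $d(y,y')<\eta$. Consider the following configurations.
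\begin{enumerate}
\item[(i)]
A route of length $1\leq n\leq L$, with no two edges parallel, which ends within distance at most $\eta'$ of its start.
\item[(ii)]
An ordered pair of nonparallel edges with the same time $i\leq2m$, traversed from a common point.
\item[(iii)]
An ordered pair of distinct hub edges ending at a common point.
\end{enumerate}
For each of (i), (ii), (iii), the sum over configurations based at $y$ of the product of the values of $2\xi$ on their edges is a cost. In~(i), include the factor~$n$. At $\xi=p$, these costs have $\I$ less than $c'$, $c'$, and $c'D_0$ respectively. For each of the three kinds we add the cost
\[
1_{\{Q1\geq\theta\}}(y)\prod\big(1-(\alpha\xi)(y,i,g)\big),
\]
the product being over all $(i,g)$ of this kind. By (\ref{E:Hub}) and~(\ref{E:Cell}), these have $\I<c'$ at~$p$. Apply Lemma~\ref{L:Round} to get~$\xi$.

Let $\Gamma_0=\{\xi\geq\frac12\}$. Let $\Gamma_1$ consist of the edges which occur in a configuration (i) or (ii) inside~$\Gamma_0$, and of the hub edges in $\Gamma_0$ whose endpoint receives more than $D_0$ hub edges of~$\Gamma_0$. Then $\Gamma_1$ is closed. By invariance, the starting points of its edges form a set of capacity less than~$3c'$. Put
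\[
\Gamma=\{\xi>\tfrac12,\ \alpha>0\}\setminus\Gamma_1 ,
\]
which is open. If no edge of a given kind starting at $y$ has $\xi>\frac12$ and $\alpha>0$, then $\prod(1-\alpha\xi)\geq1-2\sum\xi(1-\xi)$ at~$y$. So the closed set of $y$ with $Q1(y)\geq\theta$ at which $\Gamma$ lacks an outgoing edge of some kind has capacity less than $3c'+6c'<c/2$. Let $E_2$ be a closed neighborhood of this set with $\cp(E_2)<c/2$.

\emph{Step 4: the operators.}
Choose $f\in C_c(\Gamma,[0,1])$ such that each point of $Y'$ has an outgoing edge of each kind with $f=1$. The lift $\wt\Gamma$ is a graph with vertex set~$G$. The edges of a fixed time $i\leq2m$ form a matching in it. Indeed, (i) excludes loops and consecutive parallel edges, and (ii) excludes all other coincidences. Put
\[
a_i=\sum_gu_gf(\cdot,i,g),\qquad u=e^{\frac\pi2(a_{2m}-a_{2m}^*)}\cdots e^{\frac\pi2(a_1-a_1^*)}.
\]
Each factor is a direct sum of rotations along the edges of a matching. Where $f=1$, it exchanges the two vertices up to sign. Since $\alpha>0$ on~$\Gamma$, both ends of an early or late edge lie in one set $\{\gamma_k>0\}$. This gives~(1).

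Let $f'$ be $f$ on hub edges, divided by the larger of $1$ and $(\sum_{i>2m,\,g}f(\cdot,i,g)^2)^{1/2}$. Put $b=\sum_{i>2m,\,g}u_gf'(\cdot,i,g)$. Each vertex receives at most $D_0$ hub edges, so the Cauchy--Schwarz inequality gives~(2).

\emph{Step 5: the sets $C_-,C_+,C_0$.}
Each edge of $\wt\Gamma$ has two ends. Say that two distinct ends, at vertices $v$ and~$w$, \emph{clash} if $v=w$, or if $w\in Rv$ and their edges have different kinds. A \emph{chain} is a sequence of directed edges in which the terminal end of each clashes with the initial end of the next.

We claim that no chain $e_1,\dots,e_n$ with $n\leq L$ repeats an edge. Otherwise, choose $k<l$ with $e_k$ and $e_l$ parallel (as edges over~$Y$) and with $l-k$ minimal. If they are traversed in the same direction, then $e_k,\dots,e_{l-1}$ gives a configuration~(i). Suppose they are traversed in opposite directions. Then $l>k+1$, since otherwise the two clashing ends would be at one vertex and hence equal. So $e_{k+1},\dots,e_{l-1}$ gives a configuration~(i), running from the terminal vertex of $e_k$ to the initial vertex of~$e_l$. Both cases contradict the definition of~$\Gamma$.

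Consequently, in any set of fewer than $L$ edges, we can choose one end of each edge, its \emph{head}, so that no two heads clash. Indeed, the last end of a longest chain in the set clashes with nothing. Make it a head, delete its edge, and use induction.

Given~$\nu$, choose an instance of the random partition from Step~1 such that
\[
\Omega=\{v:K_1RK_1v\text{ is contained in the part of }v\}
\]
has $\nu(\Omega)>1-\ep$. For each part~$P$, there are fewer than $L$ edges with both vertices in $K_1(\Omega\cap P)$. Edges belonging to different parts have no clashing ends. Choose heads for all these edges. Let $C_-$, $C_+$, and $C_0$ be the sets of vertices carrying an early, late, and hub head respectively. They have the required separation.

Let $v,w\in\Omega'$ with $\langle u\dt_v,\dt_w\rangle\neq0$. Then there is a path from $v$ to $w$, with increasing times, which never waits at a vertex during the time of an edge there with $f=1$. Since $v,w\in\wt{Y'}$, its first edge is early and its last edge is late. Suppose $v\notin C_-$. Then the head of the first edge is its terminal end. Since two heads never share a vertex, the same holds for each subsequent edge. So $w\in C_+$, which proves~(3a).

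Hub edges leaving points of $\Omega'\setminus C_0$ have their heads at their endpoints. These endpoints are therefore all distinct, which proves~(3b).
\end{proof}

\section{Stable rank one and pure infiniteness}\label{S:Main}

We first approximate by invertible elements after adding a small summand, and then remove the summand. For nonzero $h\in C(X)_+$, put
\[
B_h=\begin{pmatrix}A&\ov{Ah}\\ \ov{hA}&\ov{hAh}+\mathbb{C}1\end{pmatrix}\subset M_2(A).
\]
A contraction $r\in\ov{hA}$ gives a unitary
\[
U(r)=\begin{pmatrix}(1-r^*r)^{1/2}&-r^*\\ r&(1-rr^*)^{1/2}\end{pmatrix}\in B_h .
\]

\begin{prp}\label{P:Radius}
For every nonzero $h\in C(X)_+$ and every contraction $x\in A$, there is a unitary $w\in B_h$ such that $w(x\oplus0)$ has spectral radius less than~$1$.
\end{prp}

\begin{proof}
Take $Y_0$, $c\leq1$, and $h_1,\dots,h_4$ from Corollary~\ref{C:Hole}. If $M(Y_0)$ is empty, there is an isometry $r\in\ov{hA}$, and $U(r)(x\oplus0)$ is nilpotent. So assume $M(Y_0)\neq\varnothing$. Take $N$ and $\theta$ from Proposition~\ref{P:Level}, and $D_0$ from Proposition~\ref{P:Forest}. These stay fixed. We construct $w$ for each $\ep>0$, and $o(1)$ refers to $\ep\to0$.

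Choose $x'=\sum_{k\in K}x_ku_k$ with $\|x-x'\|<\ep$, where $K$ is finite and symmetric. Take $R$ for $K$ and $\ep$ from Lemma~\ref{L:Part}. Put $N_1=N+\lceil N/\ep\rceil+1$, and take $\rho$ from Proposition~\ref{P:Forest}. Take $W$ from Proposition~\ref{P:Level}, with $\ep/(1+\sum\|x_k\|)$ in place of~$\ep$. Take $L$ from Proposition~\ref{P:Forest}. Let $Y$ be a marker factor of $Y_0$ thin enough for both propositions. Capacities do not increase when sets are pulled back from $Y$ to~$Y_0$.

Proposition~\ref{P:Level} gives $\Lambda$, $Z_j$, $E_1$, and~$Q$. Choose $\chi_j\in C(Y,[0,1])$, equal to $1$ near~$Z_j$, whose support lies in $\{\Lambda=j\}$ and has capacity less than~$c$. Let $\mathcal{U}$ consist of the sets
\[
\Int\{\chi_j=1\}\qquad\text{and}\qquad\{|\Lambda-n\ep|<\ep\}\setminus\bigcup_jZ_j\quad(0\leq n\leq\lceil N/\ep\rceil).
\]
Proposition~\ref{P:Forest} gives $E_2$, $E_3$, $u$, and~$b$. Note that $\|u\Lambda-\Lambda u\|\leq2\ep$.

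Put $E=E_1\cup E_2$. Use Corollary~\ref{C:Hole} to choose $r_1\in\ov{h_1A}$ and $r_2\in\ov{h_2A}$ for~$E$, $r_3\in\ov{h_3A}$ for~$E_3$, and $b_j\in\ov{h_4A}$ with $b_j^*b_j=\chi_j^2$. Put
\[
b_0=3^{-1/2}\big(r_1+r_2u+D_0^{-1/2}r_3b\big),\qquad w=U(b_N)\cdots U(b_1)\,(u\oplus1)\,U(b_0).
\]

Suppose the spectral radius is $1$ for every~$\ep$. Then $w(x\oplus0)$ has an approximate eigenvalue $\ld$ with $|\ld|=1$. An approximate eigenvector has negligible second component. So there is a unit vector $\xi\in\ell^2(G)$ such that, with $\eta=x\xi$,
\[
w(\eta,0)=(\ld\xi,0)+o(1).
\]
Then $\|\eta\|=1-o(1)$ and $x^*\eta=\xi+o(1)$. The component $b_0\eta$ created by $U(b_0)$ is not affected by the later factors, so $b_0\eta=o(1)$. Thus
\begin{equation}\label{E:Killed}
1_{\wt E}\,\eta=o(1),\qquad1_{\wt E}\,u\eta=o(1),\qquad b\eta=o(1).
\end{equation}
The first of these and Proposition~\ref{P:Level}(3) give $(\Lambda x^*-x^*\Lambda)\eta=o(1)$. Hence
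\begin{equation}\label{E:Energy}
\langle\Lambda\xi,\xi\rangle=\langle\Lambda\eta,\eta\rangle+o(1)=\langle\Lambda u\eta,u\eta\rangle+o(1).
\end{equation}

Put $(\eta_0,\omega_0)=(u\eta,0)$ and $(\eta_j,\omega_j)=U(b_j)(\eta_{j-1},\omega_{j-1})$. Then $(\eta_N,\omega_N)=(\ld\xi,0)+o(1)$. Since $b_j\Lambda=jb_j$, the unitary $U(b_j)$ commutes with $\Lambda\oplus j$. Summing the resulting identities gives
\[
\sum_{j<N}\|\omega_j\|^2=\langle\Lambda\eta_N,\eta_N\rangle+N\|\omega_N\|^2-\langle\Lambda\eta_0,\eta_0\rangle .
\]
By~(\ref{E:Energy}), every $\omega_j$ is $o(1)$. It follows that $b_j\eta_{j-1}=o(1)$ and $\eta_j=\eta_{j-1}+o(1)$. Therefore
\[
u\eta=\ld\xi+o(1),\qquad\chi_j\,u\eta=o(1)\quad(1\leq j\leq N).
\]
In the partition of Proposition~\ref{P:Forest}(1), every part which meets $\bigcup\wt Z_j$ lies over $\bigcup\{\chi_j=1\}$. So both $\xi$ and $\eta$ are $o(1)$ on $\wt E\cup\bigcup\wt Z_j$. By Proposition~\ref{P:Level}(4), they are $o(1)$ off~$\wt{Y'}$.

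Let $\nu$ be the normalization of $|\xi|^2+|\eta|^2$, and take $\Omega'$, $C_\pm$, and $C_0$ from Proposition~\ref{P:Forest}(3). Choose an instance of the random partition for $K$ such that the set $\Omega_1$ of those $v$ for which $Kv$ lies in the part of $v$ has $\nu(\Omega_1)>1-\ep$. Each part meets at most one of $C_-,C_+,C_0$. Let $P_\pm$ be the projection onto the span of the points of $\Omega_1\cap\Omega'$ whose part meets~$C_\pm$. Let $P_0$ correspond to the remaining points of $\Omega_1\cap\Omega'$.

The projection $P_-+P_0+P_+$ fixes $\xi$ and $\eta$ up to $o(1)$. By Proposition~\ref{P:Forest}(3a) and the choice of~$\Omega_1$,
\[
(P_-+P_0)\,u\,(P_++P_0)=0,\qquad(P_-+P_0)\,x'P_+=0 .
\]
Using $\eta=\ld u^*\xi+o(1)$ and then $\xi=(x')^*\eta+o(1)$, we get
\[
\|(P_++P_0)\eta\|\leq\|P_+\xi\|+o(1)\leq\|P_+\eta\|+o(1).
\]
So $P_0\eta=o(1)$. But $b$ is isometric on the range of $P_-+P_+$, and $\|b\|^2\leq D_0$. Hence $\|b\eta\|=1-o(1)$, contradicting~(\ref{E:Killed}).
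\end{proof}

We recall a theorem of R{\o}rdam and Pedersen (Theorem~2.2 of~\cite{R1}; Theorem~5 of~\cite{Pe}). Let $z$ be an element of a unital C*-algebra~$B$, with polar decomposition $z=v|z|$, and let $t>\dist(z,\GL(B))$. Then some unitary in $B$ agrees with $v$ on the spectral subspace of $|z|$ for $(t,\infty)$.

\begin{cor}\label{C:Ext}
For every nonzero $h\in C(X)_+$ and every $x\in A$, we have $x\oplus0\in\ov{\GL(B_h)}$.
\end{cor}

\begin{proof}
Put $z=x\oplus0=v|z|$, and suppose $\alpha=\dist(z,\GL(B_h))>0$. The element $z_1=v\min(|z|/\alpha,1)$ has the form $x_1\oplus0$ with $\|x_1\|\leq1$. For unitary~$w$, the distance from $z_1$ to $\GL(B_h)$ is at most the spectral radius of~$wz_1$. So, by Proposition~\ref{P:Radius}, this distance is less than some $t<1$. Hence some unitary $w'\in B_h$ agrees with $v$ on the spectral subspace of $|z|$ for $(t\alpha,\infty)$. Then $w'(|z|-t\alpha)_+$ lies in $\ov{\GL(B_h)}$ and is within $t\alpha$ of~$z$. This is a contradiction.
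\end{proof}

\begin{lem}\label{L:Int}
Let $O\subset X$ be open and nonempty. If $a\in A$ satisfies $fa=af=0$ for all $f\in C_0(O)$, then $a\in\ov{\GL(A)}$.
\end{lem}

\begin{proof}
We may assume $O\neq X$. Choose nonzero $h,h_1,h_2,h_3\in C_c(O,[0,1])$, each equal to $1$ on the support of the preceding one. Put $x=a+h_2$ and $k=h_1\oplus0$. By Corollary~\ref{C:Ext}, there is $z\in\GL(B_h)$ as close as we like to $x\oplus0$. Then $(z-1)k$ and $k(z-1)$ are small. Put
\[
z_1=(1+(z-1)k)^{-1}z,\qquad z_2=z_1(1+k(z_1-1))^{-1}.
\]
Then $z_2$ is invertible and close to $x\oplus0$, and $h\oplus0$ annihilates $z_2-1$ on both sides.

The scalar part $\ld$ of the lower right entry of $z_2$ is small and nonzero. Multiplying the second column by a phase, assume $\ld>0$. Let $e$ be far out in an approximate identity for $C^*(h)$, and put
\[
z_3=z_2\big(1\oplus(e+\ld^{-1}(1-e))\big).
\]
Then $z_3$ is invertible and close to $x\oplus(1-e)$. Let $D$ be the C*-algebra of elements of $B_h$ which have zero scalar part and are annihilated on both sides by $h\oplus0$. Then $z_3-1\in D$.

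Summing the four entries defines a homomorphism $\Phi\colon D\to A$. So $1+\Phi(z_3-1)$ is invertible in $A$ and close to $x-e$. Finally, $(x-e)(1-h_3)=a$, and $1-h_3\in\ov{\GL(A)}$.
\end{proof}

\begin{thm}\label{T:Main}
Let $G$ be a countable exact group which acts minimally and topologically freely on a compact Hausdorff space~$X$.
\begin{enumerate}
\item
If there is an invariant Borel probability measure on~$X$, then $\Cr(G,X)$ has stable rank one.
\item
If there is none, then $\Cr(G,X)$ is purely infinite.
\end{enumerate}
\end{thm}

\begin{proof}
The algebra $A=\Cr(G,X)$ is simple by~\cite{AS}. If $X$ is finite, $A$ is a matrix algebra, so assume $X$ is infinite. By the Baire Category Theorem, we may take $x_*$ to have trivial stabilizer. Then the representation on $\ell^2(G)$ is irreducible. Moreover, for $y\in A$, approximation by finite sums shows that
\begin{equation}\label{E:Excise}
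\|fyf-\langle y\dt_1,\dt_1\rangle f^2\|\to0
\end{equation}
as the support of $f\in C(X,[0,1])$ shrinks to~$x_*$.

Let $a\in A$ be neither left nor right invertible, and let $\ep>0$. There are unit vectors $\zeta,\zeta'$ with $\|a\zeta\|<\ep$ and $\|a^*\zeta'\|<\ep$. By Kadison transitivity, there are unitaries $w,w'\in A$ with $w\dt_1=\zeta$ and $w'\dt_1=\zeta'$. Put $a_1=(w')^*aw$. By~(\ref{E:Excise}), there is $f\in C(X,[0,1])$, equal to $1$ near~$x_*$, with $\|a_1f\|<2\ep$ and $\|fa_1\|<2\ep$. Lemma~\ref{L:Int} applies to $(1-f)a_1(1-f)$, which is within $4\ep$ of~$a_1$. Hence $a\in\ov{\GL(A)}$.

Thus $A$ has stable rank one if it is finite. An invariant measure gives a faithful tracial state, so (1) follows.

Suppose there is no invariant measure. Then $A$ is exact and has no tracial state, so it is not stably finite by~\cite{Ha}. Stable rank one implies stable finiteness~\cite{Ri}. By the previous paragraph, $A$ therefore contains a nonunitary isometry~$s$. Replacing $s$ by a power and using simplicity, assume $1$ is Cuntz subequivalent to $1-ss^*$.

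Let $h\in C(X)_+$ be nonzero. By Corollary~\ref{C:Ext} and the theorem of R{\o}rdam and Pedersen, $s\oplus0$ extends to a unitary $w\in B_h$. The projection $w^*((1-ss^*)\oplus0)w$ lies in $0\oplus\ov{hAh}$. So $1$ is Cuntz subequivalent to~$h$.

Finally, let $y\in A_+$ be nonzero. After a unitary conjugation, $\langle y\dt_1,\dt_1\rangle>0$. By~(\ref{E:Excise}), some nonzero $h\in C(X)_+$ is Cuntz subequivalent to~$y$. Hence so is~$1$, and $A$ is purely infinite.
\end{proof}

\section{Application to examples}\label{S:App}

We record three situations in which the question of an invariant measure is easy to decide. In none of them does the space need to be finite dimensional.

\begin{cor}
Let $G$ be a countable exact dense subgroup of a compact group~$X$, acting by translation. Then $\Cr(G,X)$ has stable rank one.
\end{cor}

\begin{proof}
The action is free and minimal, and it preserves Haar measure.
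\end{proof}

\begin{cor}
Let $G$ be a countable exact group acting minimally and topologically freely on a compact Hausdorff space~$X$. Suppose $X$ has a strongly proximal factor with more than one point. Then $\Cr(G,X)$ is purely infinite.
\end{cor}

\begin{proof}
An invariant measure on a strongly proximal space is a point mass. The factor is minimal and nontrivial, so it has no invariant measure, and neither does~$X$.
\end{proof}

\begin{exa}
Let $G=G_0\times H$, with $G_0$ countable and exact and $H$ countable and amenable. Let $G$ act minimally and topologically freely on~$X$. The set of $G_0$-invariant measures is compact, convex, and $H$-invariant, so it contains a $G$-invariant measure if it is nonempty. Thus $\Cr(G,X)$ has stable rank one if $G_0$ preserves a probability measure, and is purely infinite otherwise. This applies to $F_2\times\Z$, which does not have paradoxical towers (Example~4.16 of~\cite{GGKN}).
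\end{exa}

Our proof uses exactness through Lemma~\ref{L:Part}, and topological freeness to pass from open sets to arbitrary positive elements. It says nothing about reduced group C*-algebras, for which there are no marker factors. We expect that topological freeness can be weakened as follows, but we have not proved this.

\begin{cnj}
Let $G$ be a countable exact group acting on a compact Hausdorff space~$X$. If $\Cr(G,X)$ is simple, then it has stable rank one or is purely infinite.
\end{cnj}

\end{document}
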